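\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inter}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\renewcommand{\epsilon}{\varepsilon}

\title{Expansive homeomorphisms of simply connected four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed simply connected smooth four-manifold admits a robustly expansive diffeomorphism after connected sum with enough copies of $S^2\times S^2$. If the manifold is not spin and $b^+,b^-\geq150$, then it admits an expansive homeomorphism without any connected sum.
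\end{abstract}

\section{Introduction}

The classification of expansive surface homeomorphisms by Lewowicz and Hiraide \cite{L,Hi} shows that expansivity restricts the topology of the phase space. In particular, it excludes the two-sphere. Here a homeomorphism $f$ of a closed manifold $M$ is \emph{expansive} if $\sup_{n\in\Z}\dist(f^n(x),f^n(y))$ is bounded away from zero over all pairs $x\neq y$. A diffeomorphism is \emph{quasi-Anosov} if $\{\|Df^n(v)\|:n\in\Z\}$ is unbounded for every tangent vector $v\neq0$. Ma\~n\'e proved that the quasi-Anosov diffeomorphisms form the $C^1$-interior of the expansive ones \cite{M1}, and that they are the dynamics of those hyperbolic sets which are closed submanifolds \cite{M2}. Franks and Robinson \cite{FR} found the first example that is not Anosov, by gluing a derived from Anosov diffeomorphism of $T^3$ to its inverse. On surfaces the same gluing always leaves tangencies. Artigue \cite{Ar} used it to show that the local theory of \cite{L,Hi} fails under the weaker hypothesis of continuum-wise expansivity.

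A basic problem is to decide which manifolds of higher dimension support expansive dynamics. In dimension three the known answers are rigid. Vieitez \cite{V} showed that only the torus has an expansive $C^{1+\theta}$ diffeomorphism without wandering points. Fisher and Rodriguez Hertz \cite{FRH} showed that an orientable three-manifold with a quasi-Anosov diffeomorphism is a connected sum of copies of $T^3$ and $S^2\times S^1$, with at least one torus. For dimension four, Rodriguez Hertz, Ures and Vieitez \cite{RUV} stated that $\pi_1(M)$ must contain $\Z^4$ if $M$ has a quasi-Anosov diffeomorphism that is not Anosov. We know of no earlier example of an expansive homeomorphism of a closed simply connected four-manifold.

In this paper we show that dimension four is flexible. \emph{Every closed simply connected smooth four-manifold $M$ has a quasi-Anosov diffeomorphism after connected sum with enough copies of $S^2\times S^2$. Moreover, $M$ itself has an expansive homeomorphism if $b^+,b^-\geq150$ and, when $M$ is spin, $b_2\geq\frac{11}8|\sigma|+300$.} This is Theorem \ref{main}. As usual, $b^\pm$ are the indices of inertia of the intersection form, $b_2=b^++b^-$ and $\sigma=b^+-b^-$. The constants are not claimed to be optimal, but a quasi-Anosov diffeomorphism that is not Anosov does require $b^+,b^-\geq3$ (Proposition \ref{necessary}).

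Our theorem contradicts the statement quoted from \cite{RUV}, so let us locate the discrepancy. That paper correctly finds an attractor or repeller of codimension one, and then appeals to Plykin's work \cite{Pl}. Plykin's description gives a copy of $\Z^4$ in the fundamental group of the \emph{basin}. For a non-orientable attractor this group need not inject in $\pi_1(M)$. Indeed, the basin can be the regular part of $T^4/\pm1$, which is an open subset of the simply connected Kummer surface. Our construction starts from this basin.

\section{The examples}

We begin with a repeller with one-dimensional unstable manifolds on the regular part of $T^4/\pm1$. A quotient of this kind was used in dimension three by Zhuzhoma and Medvedev \cite{ZM}. It has sixteen ends $\RP^3\times\R$, and we close each one with an attracting piece whose stable manifolds are two-dimensional. This piece is made from a product of two surface attractors by inserting saddles, first to simplify its boundary and then to prescribe its topology and its Euler classes. Finally, since $1+2<4$, we can remove the tangencies by convex integration.

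Smooth means $C^\infty$. We fix $\lambda=3+2\sqrt2$, the larger eigenvalue of $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$. For handles, framed links and spin structures we refer to \cite{GS}.

\subsection{Attracting plugs}

A \emph{plug} consists of a manifold $W$ without boundary, a diffeomorphism $f\colon W\to W$, a smooth $Df$-invariant subbundle $E\subset TW$ and a proper continuous function $\rho\colon W\to[0,\infty)$ such that:
\begin{enumerate}
\item[(P1)] $\rho\circ f=\rho/\lambda$, and $\rho$ is a smooth submersion outside $\Lambda=\rho^{-1}(0)$;
\item[(P2)] over $\Lambda$, $Df$ uniformly contracts $E$ and uniformly expands $TW/E$.
\end{enumerate}
The compact invariant set $\Lambda$ attracts every orbit. The compact manifold $C=\{\rho\leq1\}$ is the \emph{body} of the plug, and it is a deformation retract of $W$. Replacing $(f,\rho)$ by $(f^n,\rho^{1/n})$ gives a plug with the same body.

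The following lemma is the principle behind \cite{FR}.

\begin{lem}\label{glue}
Let $(W_i,f_i,E_i,\rho_i)$, $i=1,2$, be plugs and let $h\colon W_1\setminus\Lambda_1\to W_2\setminus\Lambda_2$ be a diffeomorphism with $h\circ f_1=f_2^{-1}\circ h$. Then $M=W_1\cup_hW_2$ is a closed manifold. If $Dh(E_1)\cap E_2=0$ at every point, then the diffeomorphism $f$ of $M$ given by $f_1$ and $f_2^{-1}$ is quasi-Anosov.
\end{lem}

\begin{proof}
The function $\rho_1\cdot(\rho_2\circ h)$ descends to the compact space $(W_1\setminus\Lambda_1)/f_1$, so it lies between two positive constants. The lower bound shows that $M$ is Hausdorff, and the upper bound that it is compact.

By (P2), a vector of $TW_i\setminus E_i$ is unbounded under the positive iterates of $f_i$, since its base point approaches $\Lambda_i$. A non-zero vector of $E_i$ based on $\Lambda_i$ is unbounded under the negative iterates. By hypothesis every non-zero vector of $TM$ is of one of these kinds.
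\end{proof}

We need a precise form of Smale's derived from Anosov construction \cite{Sm}. Let $A\in SL(m,\Z)$ be congruent to the identity mod $2$. Suppose that in linear coordinates $z=(x,y)\in\R^{m-1}\times\R$ we have $A(x,y)=(Bx,\nu y)$, where $0<\nu<1$ and $B$ is diagonal with entries greater than $1$. Let $P\subset T^m$ be a non-empty set of fixed points of the involution $-1$.

\begin{lem}\label{DA}
There is a diffeomorphism $f$ of $T^m$ commuting with $-1$, equal to $A$ outside a small neighborhood of $P$, and equal to $G(x,y)=(Bx,\lambda y)$ near each $p\in P$ in coordinates centered at $p$, with the following property. For every small $r>0$, the manifold $T^m\setminus P$ is a plug, where $E$ is the $y$-direction, $\rho$ is even, and near $P$ we have $\rho(G^tz)=\lambda^{-t}$ for $|z|=r$.
\end{lem}

\begin{proof}
Near each $p$ put $f(x,y)=(Bx,F(x,y))$ with
\[
F(x,y)=\nu y+\beta(|x|)\,\omega(y).
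\]
The functions $\beta$ and $\omega$ have small compact supports. The first is non-increasing and equals $1$ near $0$. The second is odd and equals $(\lambda-\nu)y$ near $0$. We also require, for some $y_0>0$, that $\omega'$ be non-increasing on $[0,y_0]$ and that $-\nu<\omega'\leq0$ on $[y_0,\infty)$. Then $f$ is a diffeomorphism preserving $E$, and it acts as $B$ on the quotient bundle.

The local coordinates extend to a conjugacy between $f$ on the basin of repulsion of $p$ and $G$ on $\R^m$. Define $\rho$ on the punctured basins by the stated formula, and put $\rho=0$ on the complement $\Lambda$ of the basins. This function is continuous and proper, and (P1) holds.

For (P2) it is enough to show that the compact set $K=\{\partial_yF\geq1\}$ lies in the basin of $p$. If $(x,y)\in K$, $|x'|\leq|x|$ and $|y'|\leq|y|$, then $(x',y')\in K$. Hence $|F(B^{-1}x,y)|\geq|y|$, and so $f^{-1}(x,y)=(B^{-1}x,y')$ with $|y'|\leq|y|$. Thus the backward orbit stays in $K$ and converges to a fixed point $(0,y_\infty)\in K$. Between the origin and this point we have $\partial_yF\geq1$, with strict inequality near the origin. Therefore $y_\infty=0$.
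\end{proof}

\subsection{Inserting a saddle}

From now on plugs are four-dimensional, except for the two surface factors used in Section \ref{secSphere}. Consider
\[
U=\{(x,y)\in\C^2:|x||y|\leq1\},\qquad H_t(x,y)=(\lambda^tx,\lambda^{-t}y),
\]
and $U^*=U\setminus\{x=0\}$. The function $\eta=|x|y$ is constant along the flow $H$, and $(x,\eta)$ are coordinates on $U^*$, with $|\eta|\leq1$.

Let $W$ be a plug with $E$ of rank two. A \emph{tube} is a smooth embedding $\iota\colon U^*\to W\setminus\Lambda$ that sends the discs $x=\mathrm{const}$ to discs tangent to $E$ and satisfies
\[
\iota\circ H_1=f\circ\iota,\qquad \rho\circ\iota\circ H_t=\lambda^{-t}\rho\circ\iota\quad(t\in\R).
\]
A tube meets $\partial C$ in a solid torus parametrized by $(\arg x,\eta)$, so it defines a framed knot in $\partial C$. Gluing in a linear saddle along an invariant cylinder is a standard operation for Morse--Smale systems, see \cite{BGP}. The condition on $E$ makes it compatible with (P2).

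\begin{lem}\label{saddle}
For every tube, $W'=W\cup_\iota U$ is a plug, with $f$ extended by $H_1$ and $E$ extended by the $y$-direction. Its function $\rho'$ equals $\rho$ outside $U$ and satisfies $\rho'\circ H_t=\lambda^{-t}\rho'$ on $U$. Its body is obtained from $C$ by attaching a $2$-handle along the framed knot of the tube.
\end{lem}

\begin{proof}
Identify $U^*$ with its image. The function $|x|\rho$ is constant along $H$, so it lies between two positive constants. In particular, points of $U^*$ that approach $\{x=0\}$ leave every compact subset of $W$, and $W'$ is a Hausdorff manifold.

Take $\kappa>0$ with $\kappa|y|<\rho$ on $U^*$. Take a cutoff $\beta=\beta(|x||y|)$ equal to $1$ near $0$ and to $0$ on $[1/2,1]$. On $U$ put
\[
\rho'=(1-\beta)\rho+\beta\kappa|y|.
\]
On $U$ this function lies between two positive multiples of $|y|$, and on $W$ we have $\rho'\leq\rho$. So $\rho'$ is continuous, its zero set is $\Lambda'=\Lambda\cup\{y=0\}$, and (P1) holds. It is proper because each sublevel set is contained in the union of a sublevel set of $\rho$ and a compact subset of $U\cap\{|x|\leq1\}$.

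Each point of $\Lambda'$ is the origin of $U$ or is attracted by $\Lambda$. So at each point of $\Lambda'$ some positive iterate contracts $E$ by a factor $1/2$ and expands $TW'/E$ by a factor $2$, with strict inequalities. Since $\Lambda'$ is compact and invariant, (P2) follows.

Finally, consider the cobordism $\{\rho'\leq2\}\setminus\inter C$. Outside $U$ it is a product. Inside $U$ it is the region between an entrance section and an exit section of the saddle flow $H$. This is the standard model of a $2$-handle attached along the given framed knot.
\end{proof}

Tubes disjoint from $\iota$ remain tubes of $W'$, so we can insert several saddles. We call a plug \emph{oriented} if $TW$ and $E$ are oriented and $f$ preserves these orientations. Since $U^*$ is connected, inserting a saddle preserves this property.

\subsection{A plug bounded by a sphere}\label{secSphere}

\begin{prop}\label{sphere}
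There is an oriented plug, with $E$ of rank two and containing an inserted saddle, whose body is the complement of an open ball in a closed simply connected spin four-manifold $X_0$ with $b^+=b^-=7$.
\end{prop}

\begin{proof}
Let $P\subset T^2$ consist of the four fixed points of $-1$, and let $D_p$ be the disc of radius $r$ about $p\in P$. Apply Lemma \ref{DA} to $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$, once with $P$ and once with $\{0\}$. We get plugs $W_1$ and $W_2$ with bodies
\[
N_1=T^2\setminus\bigcup_{p\in P}\inter D_p,\qquad N_2=T^2\setminus\inter D_0.
\]
Near the punctures $\rho_i=r/|z|$. The involution $(-1,-1)$ acts freely on $W_1\times W_2$. Define
\[
W=(W_1\times W_2)/\pm1,\quad f=f_1\times f_2,\quad E=E_1\oplus E_2,\quad\rho=\mu(\rho_1,\rho_2).
\]
Here $\mu$ is convex, homogeneous of degree one, smooth away from the origin, and equal to the maximum outside a thin cone about the diagonal. Then $W$ is an oriented plug. Its body $C$ is $(N_1\times N_2)/\pm1$ with rounded corners.

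The boundary of $C$ is the union of the five pieces
\[
Q_*=(N_1\times\partial D_0)/\pm1,\qquad Q_p=(\partial D_p\times N_1)/\pm1\quad(p\in P),
\]
and of the twelve solid tori $(\partial D_p\times D_q)/\pm1$ with $p,q\in P$, $q\neq0$. Their cores are the knots $K_{pq}=(\partial D_p\times\{q\})/\pm1$. The pieces meet along the tori $T_{pq}=(\partial D_p\times\partial D_q)/\pm1$, $p,q\in P$. In $H_1(T_{pq})$ let $a$ and $b$ be the classes of $\partial D_p$ and $\partial D_q$, oriented counterclockwise. For odd $\epsilon$ put
\[
\ell_\epsilon=\tfrac12(\epsilon a+b).
\]
Then $a,\ell_\epsilon$ is a basis of $H_1(T_{pq})$, and so is $\ell_1,\ell_{-1}$. If $q\neq0$, then $b$ is the meridian of $K_{pq}$ and $\ell_{\pm1}$ are two consecutive framings.

\medskip
\emph{Step 1: tubes.} Take coordinates $z_j=x_j+iy_j$, $j=1,2$, centered at $(p,q)\in P\times P$. Near this point $f$ is the time-one map of the linear flow
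\[
(z_1,x_2,y_2)\mapsto(\lambda^tz_1,\lambda^tx_2,\lambda^{\tau t}y_2),
\]
where $\tau=1$ if $q=0$ and $\tau=-1$ otherwise. The bundle $E$ is tangent to the fibers of $\zeta=x_1+ix_2$. Let $c=0$ if $q\neq0$, and let $c=\pm1$ if $q=0$. For an odd integer $k$ and a small $\delta>0$, assign to $(\zeta,\eta)$, with $|\eta|\leq1$, the point given by
\[
y_1=x_2+\delta|\zeta|\eta_1,\qquad y_2=cx_1+\delta|\zeta|^\tau\eta_2,\qquad\eta_1+i\eta_2=(\zeta/|\zeta|)^k\eta.
\]
Changing the sign of $\zeta$ changes the sign of this point. So we get a map to $W$ that depends on $x=\zeta^2/|\zeta|$ and $\eta$. If $r$ and then $\delta$ are small, it is an embedding on $\lambda^{-2}r\leq|x|\leq\lambda^2r$. It takes $H$ to the linear flow, and the discs $x=\mathrm{const}$ to discs tangent to $E$.

On the core $\eta=0$ we have $z_1=\zeta$. If $q\neq0$, then $z_2=\operatorname{Im}\zeta$ lies in the local unstable manifold of $q$, where $\rho_2=0$. So $\rho=r/|z_1|$ near the core. If $q=0$, then $z_2$ is $-i\zeta$ or $i\bar\zeta$, and $\rho=\mu(r/|z_1|,r/|z_2|)$ near the core. In both cases the linear flow multiplies $\rho$ by $\lambda^{-t}$.

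Extend the map to $U^*$ by $\iota\circ H_1=f\circ\iota$. Two points with the same image have the same value of $\rho$, and a common iterate takes both to the range $1\leq\rho\leq\lambda$, where the map is injective. Thus $\iota$ is a tube. For the same reason, tubes built at different points $(p,q)$ are disjoint.

If $q\neq0$, the knot of the tube is isotopic to $K_{pq}$ by an isotopy supported near $(p,q)$. If $q=0$, it is a curve on $T_{p0}$ of class $\ell_1$ or $\ell_{-1}$, according to the choice of $c$. Replacing $k$ by $k+2$ adds one full twist, so all framings occur.

\medskip
\emph{Step 2: the framings.} The manifold $W$ is an open subset of the regular part of $T^4/\pm1$. A lift of $-I$ to $\mathrm{Spin}(4)$ has order two. Together with the constant framing of $T^4$ it defines a spin structure on this regular part, invariant under the translations by $P\times P$.

Of two consecutive framings of a knot, exactly one allows a given spin structure to extend over the $2$-handle. For $K_{pq}$ this selects one of $\ell_{\pm1}$. By translation invariance the sign is the same for all twelve knots.

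Now twist the spin structure by the following class in $H^1(\,\cdot\,;\Z/2)$. To the deck transformation $v\mapsto\pm v+(m,n)$, where $m,n\in\Z^2$, it assigns the first coordinate of $n$ mod $2$. The knot $K_{pq}$ represents $v\mapsto-v+(2p,2q)$, so the selected sign changes for exactly two of the three points $q\neq0$. The framings selected by the new spin structure are therefore $\ell_{\epsilon_q}$, where $\epsilon_q=\pm1$ does not depend on $p$, and
\[
\epsilon_0:=-\sum_{q\neq0}\epsilon_q=\pm1.
\]
Insert twelve saddles with these framings. The new body is spin.

\medskip
\emph{Step 3: the boundary.} The piece $Q_p$ is an oriented circle bundle, with fiber $a$, over the four-holed sphere $N_1/\pm1$. The curves $\ell_\epsilon$ are sections over the boundary circles. The four curves $b$ bound a copy of $N_1$, and $H_1(Q_p)$ is torsion-free. Hence, for any four odd integers $n_q$, the sum of the curves $\ell_{n_q}\subset T_{pq}$ is homologous to $\frac12(\sum n_q)\,a$. Filling the four boundary tori along these curves thus gives the circle bundle over $S^2$ with Euler number $\pm\frac12\sum n_q$.

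Our surgeries fill three boundary tori of $Q_p$, along the curves $\ell_{\epsilon_q}$. The result is a circle bundle over a disc, that is, a solid torus. By the relation above its meridian is $\ell_{\epsilon_0}=\pm\frac12(a+\epsilon_0b)$. Now apply the same computation to $Q_*$, with $a$ and $b$ interchanged. The whole surgered boundary is the circle bundle over $S^2$ with Euler number $\pm\frac12\cdot4=\pm2$.

Fix $p$ and take the tube at $(p,0)$ whose knot has class $\ell_{-\epsilon_0}$. This knot meets the meridian $\ell_{\epsilon_0}$ once. So it is isotopic to the core of the solid torus, which is a fiber of the circle bundle. Its exterior is therefore a solid torus. The meridian of the exterior is $2l+m$, where $m$ is the meridian of the knot and $l$ is a suitable longitude. Both $l$ and $l+m$ meet $2l+m$ once, so surgery with either of these consecutive framings gives $S^3$. Insert a thirteenth saddle with the one for which the spin structure extends.

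\medskip
\emph{Step 4: the body.} The manifold $(N_1\times N_2)/\pm1$ is a bundle whose base and fiber are surfaces with boundary. So it is built with handles of index at most two, and the same holds for the final body. The fundamental group of the final body is therefore a quotient of that of its boundary $S^3$. Its Euler characteristic is $\frac12(-4)(-1)+13=15$. Adding a ball we get a simply connected spin manifold $X_0$ with $b_2=14$. By Rokhlin's theorem its signature is a multiple of $16$, hence zero.
\end{proof}

\subsection{Braids and Euler classes}

A closed connected oriented smooth four-manifold is \emph{admissible} if it has a handle decomposition without handles of index one or three. Examples are $S^4$, $\CP^2$, $S^2\times S^2$ and the $K3$ surface \cite{HKK}, with either orientation, and their connected sums.

Let $D$ be the disc bundle over $S^2$ with Euler number $-2$, so that $\partial D=\RP^3$. If a compact oriented four-manifold $C$ has boundary $\RP^3$, then $H^2(C,\partial C;\Q)=H^2(C;\Q)$. So any two classes $u,s\in H^2(C;\Z)$ have a product $u\cdot s\in\Q$. It is computed from their values on a basis of $H_2(C)$ using the inverse of the intersection matrix.

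\begin{prop}\label{cap}
For every admissible $X$ there is an oriented plug, with $E$ of rank two and with body
\[
C=D\,\#\,X_0\,\#\,(S^2\times S^2)\,\#\,X,
\]
such that the Euler classes $u$ of $TW/E$ and $s$ of $E$ satisfy
\begin{equation}\label{euler}
u|_{\partial C}\neq0\qquad\text{and}\qquad u\cdot s=\chi(C)-\tfrac12 .
\end{equation}
\end{prop}

\begin{proof}
Start with the plug of Proposition \ref{sphere}, and let $U$ be the chart of one of its saddles. Orient $TW/E$, $E$ and $W$ by the complex coordinates $x$, $y$ and $(x,y)$. This fixes the orientation of $X_0$.

The boundary of the body meets $U$ in a solid torus with coordinates $(x|y|,\arg y)$. Let $\Delta$ be a small disc about $3/4$ in the $\eta$-plane. The subset $\{\eta\in\Delta\}$ is a standard solid torus of revolution inside the ball $\{|\arg y|\leq\pi/2\}$. It has coordinates $(x/|x|,\eta)\in S^1\times\Delta$, and the circles $\eta=\mathrm{const}$ are unlinked. By Alexander's theorem every link in this ball is isotopic to a closed braid in $S^1\times\Delta$.

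Let $\theta\mapsto(e^{iw\theta},\gamma(\theta))$ be a component of a closed braid, with $w\geq1$ strands. For $k\in\Z$ and small $\delta>0$ the formulas
\[
x=|x'|e^{iw\theta},\qquad\eta=\gamma(\theta)+\delta e^{ik\theta}\eta',\qquad\theta=\arg x',
\]
define a tube with coordinates $(x',\eta')$. The tubes of different components are disjoint. For $k=0$ the framing is the writhe $\operatorname{wr}$ of the component, and each unit of $k$ adds a full twist. So every framing $n$ occurs, with $k=\pm(n-\operatorname{wr})$. The sign is the same for all braids and will not matter. By Lemma \ref{saddle} we can attach $2$-handles along any framed closed braid.

Let $S$ be the homology class of such a handle. It is represented by the disc $\{|x'|\leq1,\ y'=0\}$ together with a chain in the contractible set $U$. Both $TW/E$ and $E$ are trivialized in each of the two saddle charts. Along $|x'|=1$ the transition maps are homotopic to multiplication by $e^{i(w-1)\theta}$ and by $e^{ik\theta}$, respectively. Therefore
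\begin{equation}\label{values}
u(S)=1-w,\qquad s(S)=-k=\mp(n-\operatorname{wr}).
\end{equation}

We use the split union of three framed links. The first describes $X$ and is braided in any way. The second is an unknot with framing $-2$. The third is a Hopf link with framings $0,0$. However they are braided, the new body is the stated manifold $C$. The number $u\cdot s$ is the sum of the contributions of its four summands. Those of $X_0$ and $X$ are integers, because their intersection forms are unimodular.

Present the unknot with two strands and writhe $\epsilon=\pm1$. Then $u(S)=-1$. Since $H^2(\partial C;\Z)=\Z/2$ is the cokernel of the intersection form, this gives $u|_{\partial C}\neq0$. By (\ref{values}), the contribution of $D$ is $\pm(2+\epsilon)/2$. Its two possible values lie in $\frac12+\Z$ and differ by one. Choose $\epsilon$ so that the contributions of $X_0$, $X$ and $D$ add up to a number that differs from $\chi(C)-\frac12$ by an even integer.

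Present the Hopf link with one strand for each component. Then apply $j\geq0$ Markov stabilizations to the first component and one to the second, all of the same sign $\epsilon'$. Each stabilization adds one to the number of strands and $\epsilon'$ to the writhe of its component. By (\ref{values}), on the two new classes $u$ takes the values $(-j,-1)$ and $s$ the values $\pm\epsilon'(j,1)$. The contribution of $S^2\times S^2$ is thus $\pm2\epsilon'j$. This can be any even integer, so (\ref{euler}) can be achieved.
\end{proof}

\subsection{Removing the tangencies}

First we define the repeller. The polynomial $t(t-3)(t-6)(t-9)+1$ has one root in each of the intervals $(0,1)$, $(1,3)$, $(6,7)$ and $(7,9)$. So a power of its companion matrix satisfies the hypotheses of Lemma \ref{DA}. Apply that lemma with all sixteen fixed points of $-1$ and pass to the quotient. We get a plug
\[
Z=(T^4\setminus\{16\text{ points}\})/\pm1.
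\]
Denote its diffeomorphism by $g$ and its line field by $L$. The complement of its attractor consists of sixteen \emph{ends} $(\R^4\setminus\{0\})/\pm1$. On each of them $g$ is linear and $L$ is a constant direction. The body of $Z$ is the complement of the sets $\{0<|z|<r\}/\pm1$. Replacing each of these sets by a copy of $D$ is the Kummer construction of the $K3$ surface.

Let $(W,f,E,\rho)$ be a plug given by Proposition \ref{cap}, and put $Y=\partial C=\RP^3$. The function $\log_\lambda\rho$ makes $(W\setminus\Lambda)/f$ an orientable bundle over the circle with fiber $Y$. Every orientation-preserving diffeomorphism of $\RP^3$ is isotopic to the identity \cite{Bo}. Hence $f$ on $W\setminus\Lambda$ is smoothly conjugate to the unit translation of $Y\times\R$. The same holds for $g^{-1}$ on an end of $Z$.

We can therefore identify $W\setminus\Lambda$ with an end of $Z$ so that $f=g^{-1}$, the set $C\setminus\Lambda$ becomes $\{0<|z|\leq r\}/\pm1$, and $\partial C=\partial D$ is attached as in the Kummer construction. The plane field $E$ and the line field $L$ then descend to
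\[
V_n=(W\setminus\Lambda)/f^n\cong Y\times\R/n\Z.
\]

\begin{lem}\label{formal}
On $V_4$ the inclusion $L\to TV_4$ is homotopic, through injective bundle maps, to a map into $E^\perp$.
\end{lem}

\begin{proof}
We first work over $Y$. Let $j_0\colon L\to TC|_Y$ be the inclusion. The line bundle $L$ is not orientable over $\RP^3$, so $w_1(L)^2\neq0$. By (\ref{euler}), the orientable plane bundle $\Hom(L,E^\perp)$ has
\[
w_2=w_1(L)^2+(u\bmod2)=0\quad\text{over }Y.
\]
Reduction mod $2$ is injective on $H^2(Y;\Z)$. So this bundle is trivial over $Y$, and there is an injective map $j_1\colon L\to E^\perp$ over $Y$. We show that $j_1$ is homotopic to $j_0$.

For an injective map $j\colon L\to TC|_Y$, let $e(j)$ be the integral over $C$ of the Euler form of a metric connection on $TC$ for which the line $j(L)$ is parallel along $Y$. The Euler form vanishes wherever there is a parallel line. By Stokes' theorem on $C\times[0,1]$, the number $e(j)$ depends only on the homotopy class of $j$.

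Such homotopy classes are classes of sections of an orientable $S^3$-bundle over $Y$. Two of them can be made equal outside a ball, and they are equal if and only if their difference class in $H^3(Y;\Z)=\Z$ vanishes. Over the ball $L$ is trivial, and the difference class is the usual relative Euler number of two vector fields. So for $j_0$ and $j_1$ it equals $\pm(e(j_1)-e(j_0))$.

To compute $e(j_1)$, take a sum of connections on $E^\perp\oplus E$, the first being flat near $Y$ with $j_1(L)$ parallel. This gives $e(j_1)=u\cdot s$. To compute $e(j_0)$, take a Riemannian metric on $C$ which near $Y$ is the flat metric of $\R^4/\pm1$. The boundary term of the Gauss--Bonnet--Chern formula is $1$ for a round ball in $\R^4$, so here it is $\frac12$. Thus $e(j_0)=\chi(C)-\frac12$. By (\ref{euler}), the maps $j_0$ and $j_1$ are homotopic.

It remains to extend the deformation from $Y\times\{0\}$ to $V_n$. We have to deform a section of the $S^3$-bundle of $\Hom(L,TV_n)$ into the $S^1$-bundle of $\Hom(L,E^\perp)$. Both vector bundles are orientable, so the obstructions lie in the untwisted groups
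\[
H^k(V_n,Y;\pi_k(S^3,S^1))\cong H^{k-1}(Y;\pi_k(S^3,S^1)),\qquad k=2,3,4.
\]
These are $H^1(Y;\Z)=0$, $H^2(Y;\Z)=\Z/2$ and $H^3(Y;\Z/2)=\Z/2$. The covering $(V_{2n},Y)\to(V_n,Y)$ induces multiplication by two on them. So the obstruction in degree three vanishes on $V_2$, and the remaining one vanishes on $V_4$.
\end{proof}

The next lemma turns this homotopy into an isotopy. Its proof uses corrugations, as in Gromov's convex integration \cite{Gr}. We proceed in steps of a fixed small size, so that the corrugated maps remain diffeomorphisms.

\begin{lem}\label{isotopy}
Let $V$ be a closed Riemannian four-manifold, $E$ a smooth plane field with $E^\perp$ oriented, and $L$ a smooth line field. Suppose that the inclusion $L\to TV$ is homotopic, through injective bundle maps, to a map into $E^\perp$. Then there is a diffeomorphism $h$ of $V$, isotopic to the identity, such that $Dh(L)\cap E=0$ at every point.
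\end{lem}

\begin{proof}
Regard $Q=E^\perp$ as a Hermitian line bundle. Call a smooth real bundle map $\alpha\colon TV\to Q$ a \emph{projection} if $\alpha\alpha^*$ is the identity. Put $\epsilon=1/1000$.

\medskip
\emph{Claim. Let $\alpha$ be a projection and let $L$ be any smooth line field. Suppose that there is a nowhere zero smooth section $\sigma$ of $\Hom(L,Q)$ with $|\sigma-\alpha|_L|\leq\epsilon$. Then $\alpha$ is nowhere zero on $Dh(L)$ for some $h$ isotopic to the identity.}
\medskip

The claim implies the lemma. Indeed, the given homotopy lifts to a path of orthogonal automorphisms of $TV$. So there is a path of projections $\alpha_t$ such that $\alpha_0$ is nowhere zero on $L$ and $\ker\alpha_1=E$. Suppose that $\alpha_t$ is nowhere zero on a line field $L'$ and that $|\alpha_{t'}-\alpha_t|\leq\epsilon$. Then the claim applies to $\alpha_{t'}$, $L'$ and $\sigma=\alpha_t|_{L'}$. Since $\epsilon$ does not depend on the line field, finitely many steps reach $t=1$.

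To prove the claim put $\sigma_0=\sigma+\epsilon\sigma/|\sigma|$ and $d=\sigma_0-\alpha|_L$. Then $|\sigma_0|\geq\epsilon$ and $|d|\leq2\epsilon$. Refining a cover by small flow boxes, we get an open cover $O_1,\dots,O_m$ of $V$ of multiplicity at most five with the following property. On $O_j$ there are a unit vector field $v_j$ spanning $L$ and a function $\varphi_j$ with $D\varphi_j(v_j)=1$ and $|D\varphi_j|\leq2$.

Take a subordinate partition of unity $\beta_j$. Take cutoffs $0\leq\chi_j\leq1$ supported in $O_j$ and equal to $1$ on the support of $\beta_j$. Fix a smooth $2\pi$-periodic function $\psi$ with mean $1$ and $0\leq\psi\leq4$, supported where $\cos\geq1/2$. Let $\Psi$ be a periodic primitive of $\psi-1$.

We define sections $\sigma_j$ of $\Hom(L,Q)$ with $|\sigma_j|\geq\epsilon$, and vector fields $\xi_j$, by induction. Outside $O_j$ put $\sigma_j=\sigma_{j-1}$ and $\xi_j=0$. On $O_j$ consider the sections of $Q$
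\[
A_j=18\epsilon\chi_j\,\frac{i\,\sigma_{j-1}(v_j)}{|\sigma_{j-1}|},\qquad B_j=\beta_j\,d(v_j),
\]
and for a large number $N_j$ put
\begin{align*}
\sigma_j(v_j)&=\sigma_{j-1}(v_j)+\cos(N_j\varphi_j)A_j-\psi(N_j\varphi_j)B_j,\\
\xi_j&=N_j^{-1}\alpha^*\big(\sin(N_j\varphi_j)A_j-\Psi(N_j\varphi_j)B_j\big).
\end{align*}
The vector $A_j$ is orthogonal to $\sigma_{j-1}(v_j)$. So $|\sigma_j|\geq|\sigma_{j-1}|$ wherever $\psi(N_j\varphi_j)B_j=0$. At the other points $\chi_j=1$ and $\cos(N_j\varphi_j)\geq1/2$, and the component of $\sigma_j(v_j)$ along $A_j$ is at least $9\epsilon-8\epsilon$. Hence $|\sigma_j|\geq\epsilon$ everywhere.

The sections $A_j$ and $B_j$ do not depend on $N_j$. Therefore
\[
\nabla\xi_j=D\varphi_j\otimes\alpha^*\big((\sigma_j-\sigma_{j-1}+\beta_jd)(v_j)\big)+O(1/N_j).
\]
The main term has norm at most $2(18\epsilon+6\epsilon)$. Given $\delta>0$, choose the numbers $N_j$ successively so that $|\xi_j|\leq\delta$ and the error term has norm at most $\epsilon/10$. Put $\xi=\sum\xi_j$. At most five terms contribute at each point, and $\alpha|_L+\sum_j(\sigma_j-\sigma_{j-1}+\beta_jd)=\sigma_m$. So for every unit vector $v\in L$ we have
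\[
|\xi|\leq5\delta,\qquad|\nabla\xi|\leq250\epsilon=\tfrac14,\qquad|\alpha(v+\nabla_v\xi)-\sigma_m(v)|\leq\epsilon/2.
\]

Define $h_t(z)=\exp_z(t\xi(z))$ for $0\leq t\leq1$. After parallel transport, $Dh_t=I+t\nabla\xi+O(\delta)$, with a constant depending only on the metric. For small $\delta$ each $h_t$ is a local diffeomorphism homotopic to the identity, hence a diffeomorphism. Moreover $|\alpha(Dh_1(v))|\geq\epsilon/2-O(\delta)$, with a constant depending only on the metric and on $\alpha$. This is positive for small $\delta$.
\end{proof}

\subsection{Expansive four-manifolds}

Consider the closed simply connected spin manifold
\[
M_0=K3\,\#\,16X_0\,\#\,16(S^2\times S^2).
\]
It has $b^+=3+16\cdot8=131$ and $b^-=19+16\cdot8=147$.

\begin{prop}\label{assemble}
For every admissible $X$, the manifold $M_0\#X$ has a smooth quasi-Anosov diffeomorphism.
\end{prop}

\begin{proof}
Take sixteen plugs from Proposition \ref{cap}, one for $X$ and fifteen for $S^4$. Attach them to the ends of $Z$ by the identifications described before Lemma \ref{formal}. The result is the Kummer construction with each copy of $D$ replaced by the corresponding body, that is, $M_0\#X$.

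For each end, Lemmas \ref{formal} and \ref{isotopy} give an isotopy of $V_4$ that moves $L$ to a line field nowhere contained in $E$. Lift it to an isotopy of the end, starting at the identity and commuting with $f^4$, and compose the identification with it. The glued manifolds form a smooth proper family over $[0,1]$, so they are all diffeomorphic to $M_0\#X$. For the last one, Lemma \ref{glue} applies to the fourth powers of the disjoint union of the sixteen plugs and of $Z$.
\end{proof}

We recall three classical facts. An indefinite unimodular form is determined by its rank, signature and parity, see \cite{GS}. Two closed simply connected smooth four-manifolds with isomorphic intersection forms are homeomorphic, by Freedman \cite{Fr}. They become diffeomorphic after connected sum with enough copies of $S^2\times S^2$, by Wall \cite{W}.

\begin{teo}\label{main}
Let $M$ be a closed simply connected smooth four-manifold.
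\begin{enumerate}
\item For all sufficiently large $k$, the manifold $M\#k(S^2\times S^2)$ admits a smooth quasi-Anosov, and hence $C^1$-robustly expansive, diffeomorphism.
\item Suppose that $b^+(M),b^-(M)\geq150$. If $M$ is spin, suppose also that $b_2(M)\geq\frac{11}8|\sigma(M)|+300$. Then $M$ admits an expansive homeomorphism, topologically conjugate to a quasi-Anosov diffeomorphism.
\end{enumerate}
\end{teo}

\begin{proof}
Under the hypotheses of the second item we find an admissible $X$ such that $M_0\#X$ and $M$ have isomorphic intersection forms. If $M$ is not spin, take
\[
X=(b^+-131)\,\CP^2\,\#\,(b^--147)\,\overline{\CP^2}.
\]
If $M$ is spin, by Rokhlin's theorem we can orient it so that $\sigma=-16m$ with $m\geq0$. The hypothesis then reads $b^+\geq3m+150$. Take
\[
X=\begin{cases}
(m-1)K3\,\#\,(b^+-3m-128)(S^2\times S^2)&\text{if }m\geq1,\\
\overline{K3}\,\#\,(b^+-150)(S^2\times S^2)&\text{if }m=0.
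\end{cases}
\]
In each case the rank, signature and parity agree. By Freedman's theorem $M$ is homeomorphic to $M_0\#X$. Expansivity is invariant under conjugacy, so Proposition \ref{assemble} gives the second item.

For an arbitrary $M$, some $M\#k_0(S^2\times S^2)$ satisfies the hypotheses of the second item. So it has the intersection form of $M_0\#X$ for an admissible $X$. By Wall's theorem, for all large $l$ the manifold $M\#(k_0+l)(S^2\times S^2)$ is diffeomorphic to $M_0\#X\#l(S^2\times S^2)$. Since $X\#l(S^2\times S^2)$ is admissible, Proposition \ref{assemble} gives the first item.
\end{proof}

For instance, a smooth hypersurface of degree $d$ in $\CP^3$ is simply connected, has $b_2=d^3-4d^2+6d-2$ and $\sigma=-d(d^2-4)/3$, and is spin exactly when $d$ is even. So it admits an expansive homeomorphism for every $d\geq11$. Also, by Ma\~n\'e's embedding theorem \cite{M2}, every manifold in the first item is a hyperbolic set of a diffeomorphism of a larger manifold.

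The argument of \cite{RUV} still gives a restriction, on the intersection form instead of the fundamental group.

\begin{prop}\label{necessary}
If a closed connected oriented four-manifold has a quasi-Anosov diffeomorphism $f$ that is not Anosov, then $b^+\geq3$ and $b^-\geq3$.
\end{prop}

\begin{proof}
As shown in Sections 2 and 3 of \cite{RUV}, either $f$ or $f^{-1}$ has an expanding attractor of codimension one. Passing to a power, we may take it connected and mixing. Let $B$ be its basin. We use Plykin's theorem \cite{Pl}, as stated in Section 4 of \cite{FRH}. There is a covering $\pi\colon\tilde B\to B$ of degree one or two such that $\tilde B$ is homeomorphic to $T^4$ minus a finite set. The dynamics lifts to a map that commutes with the deck group and acts on $H_1(\tilde B)=\Z^4$ as a hyperbolic matrix $A$ with exactly one eigenvalue in the unit disc.

The intersection form of $\tilde B$ is that of $T^4$, with $b^+=b^-=3$. This settles the case of degree one. Otherwise let $\theta$ be the deck involution. The characteristic polynomial of $A$ is irreducible over $\Q$, because each non-constant monic integer factor has a root in the unit disc. The rational eigenspaces of $\theta_*$ are $A$-invariant, so $\theta_*=\pm I$ on $H_1$. Hence $\theta$ acts trivially on $H^2(\tilde B;\Q)=\bigwedge^2H^1(\tilde B;\Q)$, and on its dual. For $a,b\in H_2(\tilde B;\Q)$ we get
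\[
\pi_*a\cdot\pi_*b=a\cdot b+a\cdot\theta_*b=2\,a\cdot b,
\]
and the conclusion follows.
\end{proof}

Theorem \ref{main} says nothing about manifolds with small second Betti number, and our examples have wandering points. We close with some questions. What is the least second Betti number of a simply connected four-manifold with an expansive homeomorphism? Can such a homeomorphism be transitive? For which other fundamental groups does the first item of Theorem \ref{main} hold?

\end{document}
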